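\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{conge}[teo]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\numberwithin{equation}{section}

\def\ricc{{\mathrm{Ric}}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CP{{\mathbb{CP}}}
\def\RP{{\mathbb{RP}}}
\def\WW{{\mathfrak W}^2}
\def\DD{{\mathcal D}}
\def\eps{\varepsilon}
\newcommand{\inte}{\operatorname{int}}

\title[The infimum of the Weyl functional]{The infimum of the Weyl functional on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

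\begin{abstract}
We compute the infimum of the quadratic curvature functional $\mathfrak{W}^2=\int |W_g|^2\,dV_g$ on every closed four-manifold $M$: it equals $48\pi^2|\tau(M)|$ if $M$ is orientable, and zero otherwise. In particular it vanishes on $S^2\times S^2$, which disproves a conjecture of Kobayashi. We also show that on any four-manifold, compact or not, the only minimizers under compactly supported variations are the half conformally flat metrics.
\end{abstract}

\maketitle

\begin{center}
{\bf AMS subject classification: 53C21, 53C25, 58E11, 57R65}
\end{center}

\section{Introduction}

The subject of this paper is the minimization, in dimension four, of the quadratic curvature functional
$$
\WW(g)=\int_M |W_g|^2\,dV_g .
$$
All manifolds and metrics are smooth. We write $W_g$, $\ricc_g$ and $R_g$ for the Weyl tensor, the Ricci tensor and the scalar curvature of $g$, and we use the tensor norm $|W|^2=W_{ijkl}W_{ijkl}$. The Euler characteristic and the signature are denoted by $\chi$ and $\tau$. Every quadratic curvature functional is a linear combination of $\WW$ and of
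$$
\mathfrak{r}^2=\int_M|\ricc_g|^2\,dV_g,\qquad \mathfrak{S}^2=\int_M R_g^2\,dV_g .
$$
On a closed four-manifold, the Chern--Gauss--Bonnet formula
\begin{equation}\label{eq-gb}
32\pi^2\chi(M)=\WW-2\,\mathfrak{r}^2+\tfrac23\,\mathfrak{S}^2
\end{equation}
leaves only two independent functionals, $\mathfrak S^2$ and $\WW$.

Each of them has a class of evident minimizers, and one would like to know how much of the variational problem this class accounts for. For $\mathfrak S^2$ these are the scalar flat metrics, and the question is by now well understood. In dimension $n\geq5$, complete critical metrics with finite energy are scalar flat. This was proved by Catino, Mastrolia and Monticelli under a lower bound on $R_g$ \cite{CMM1} and for $n\geq10$ \cite{CMM2}, and by Zhang \cite{Zhang} for $5\leq n\leq 9$. See \cite{CMM3} for dimensions three and four and for examples with infinite energy. On closed four-manifolds, the infimum of $\mathfrak S^2$ is determined by the Yamabe invariant.

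Much less is known about $\WW$. It is conformally invariant, and its critical points are the Bach-flat metrics \cite[Chapter 4]{Besse}. If $M$ is closed and oriented, then $W=W^++W^-$ and
\begin{equation}\label{eq-sign}
48\pi^2\tau(M)=\int_M\big(|W^+_g|^2-|W^-_g|^2\big)\,dV_g .
\end{equation}
Therefore the invariant
$$
\nu(M):=\inf_g\WW(g)
$$
is at least $48\pi^2|\tau(M)|$. The evident minimizers are the metrics that realize this bound, namely the \emph{half conformally flat} ones, for which $W^+\equiv0$ or $W^-\equiv0$. On a non-orientable manifold we take this term to mean $W\equiv0$.

The study of $\nu$ goes back to Kobayashi \cite{Kob}. He showed that it is subadditive under connected sums and that it vanishes in the presence of a free circle action. The first test case is $S^2\times S^2$, which has zero signature but, by Kuiper's theorem \cite{Kui}, no locally conformally flat metric. Kobayashi proved that the product of two unit spheres is a stable critical point, and the following conjecture bears his name (see \cite{LeB1}).

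\begin{conge}\label{conj}
The product of two unit spheres minimizes $\WW$ on $S^2\times S^2$, that is, $\nu(S^2\times S^2)=\frac{256}{3}\pi^2$.
\end{conge}

Gursky \cite{Gur} proved the conjectured lower bound for conformal classes with non-negative Yamabe constant. LeBrun \cite{LeB1} proved it for conformal classes of symplectic type, and considered the same question for the conformally K\"ahler Einstein metrics on all del Pezzo surfaces.

In the opposite direction, several constructions lower the energy at the price of changing the manifold. Taubes \cite{Tau} showed that $M\#k\overline{\CP}{}^2$ admits a metric with $W^+\equiv 0$ for $k$ large. Kapovich \cite{Kap} showed that a spin manifold becomes locally conformally flat after a suitable connected sum. LeBrun \cite{LeB2} found metrics violating Gursky's inequality on connected sums of many copies of $S^2\times S^2$. Malchiodi and Malizia \cite{MM1,MM2} proved that certain connected sums strictly decrease the energy, with a view to the existence of minimizers (see also \cite{ACR}). As far as we know, $\nu(M)$ had been computed only for special manifolds, and Conjecture \ref{conj} was open.

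Our main result determines $\nu$ in all cases.

\begin{teo}\label{teo-inf}
Let $M$ be a closed connected four-manifold. Then
$$
\inf_g\int_M|W_g|^2\,dV_g=
\begin{cases}
48\pi^2|\tau(M)| & \text{if $M$ is orientable,}\\
0 & \text{if $M$ is not orientable.}
\end{cases}
$$
\end{teo}

In particular $\nu(S^2\times S^2)=0$, so Conjecture \ref{conj} is false. Its analogue fails on every del Pezzo surface other than $\CP^2$. Unlike the infimum of $\mathfrak S^2$, that of $\WW$ depends neither on the smooth structure nor on the fundamental group.

Theorem \ref{teo-inf} also shows that a closed manifold carries no minimizers besides the evident ones. Our second result extends this uniqueness to the non-compact setting, with no assumption of completeness or finite energy. We call $g$ \emph{minimizing} if $\int_K|W_g|^2dV_g\leq\int_K|W_{g'}|^2dV_{g'}$ whenever $K$ is compact and $g'=g$ outside $K$.

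\begin{teo}\label{teo-min}
A metric $g$ on a connected four-manifold is minimizing if and only if it is half conformally flat. Moreover, if $W^+_g$ and $W^-_g$ are both non-zero at a point, then the energy can be strictly decreased by changing $g$ in an arbitrarily small neighborhood of that point.
\end{teo}

We record three consequences of Theorem \ref{teo-inf}. The last one concerns the family $\mathfrak F^2_t=\mathfrak r^2+t\,\mathfrak S^2$ studied in \cite{CMM1} and the $Q$-curvature $Q=\frac16(-\Delta R+R^2-3|\ricc|^2)$.

\begin{cor}\label{cor-main}
Let $M$ be a closed, connected, oriented four-manifold.
\begin{itemize}
\item[(i)] If $M$ is simply connected, $\tau(M)=0$ and $M$ is not diffeomorphic to $S^4$, then $\WW$ has no minimizer on $M$.
\item[(ii)] If $\tau(M)\leq0$, then for every $\eps>0$ there is a metric of unit volume with $|W^+|<\eps$ at every point. If $\tau(M)=0$, one can require $|W|<\eps$.
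\item[(iii)] One has $\inf_g\mathfrak F^2_{-1/3}=-8\pi^2\big(2\chi(M)-3|\tau(M)|\big)$. Hence $M$ admits a metric with positive total $Q$-curvature if and only if it satisfies the strict Hitchin--Thorpe inequality $2\chi(M)>3|\tau(M)|$.
\end{itemize}
\end{cor}

The proofs rest on one new fact: \emph{removing an embedded torus with trivial normal bundle, and replacing it by a flat cylindrical end, costs arbitrarily little energy} (Proposition \ref{pro-torus}). Since a surface has zero capacity in dimension four, we can first make the metric flat near the torus. There we perform the conformal change
\begin{equation}\label{eq-conf}
\rho^{-2}\big(\gamma+d\rho^2+\rho^2d\theta^2\big)=\frac{\gamma+d\rho^2}{\rho^2}+d\theta^2 ,
\end{equation}
where $\gamma$ is the flat metric of the torus and $(\rho,\theta)$ are polar coordinates in the normal directions. The right-hand side is the product of a circle with a hyperbolic three-manifold, whose cross-sections expand without bound as $\rho\to0$. We replace this end of infinite volume by a hyperbolic link complement of finite volume, which can be chosen to fit it as closely as we wish. The product with the circle is still locally conformally flat, and its ends are now collapsed. These ends can be filled in or glued together almost for free. It follows that $\nu$ is unchanged by surgery on circles and on two-spheres, and a bordism argument gives Theorem \ref{teo-inf}.

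The remaining ingredients have precedents. Collapsing a flat end is a standard device \cite{CG,Kob}, related to Anderson's Dehn filling \cite{And}. Hyperbolic ends of infinite volume are approximated by knot complements in \cite{PS}; the elementary Lemma \ref{lem-link} suffices for us. Ordinary surgeries are traded for surgeries on tori in the work of Iwase \cite{Iw} and Baykur--Sunukjian \cite{BS}, and the use of bordism follows Gromov--Lawson \cite{GL}. The interaction term in the proof of Theorem \ref{teo-min} was found by Gursky and Viaclovsky \cite{GV}, and was used to lower the energy of connected sums in \cite{MM1,MM2}. We prove the versions that we need.

By Gursky's theorem, our almost minimizing metrics on $S^2\times S^2$ have negative Yamabe constant. Our method says nothing about minimization among metrics of positive scalar curvature, nor about $\int|W|^{n/2}$ for $n\geq5$.

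Section \ref{sec-flat} collects three elementary gluing lemmas, and Section \ref{sec-torus} shows how to remove a torus. Theorem \ref{teo-inf} and Corollary \ref{cor-main} are proved in Section \ref{sec-inf}, and Theorem \ref{teo-min} in Section \ref{sec-min}.

\section{Manifolds with flat cylindrical boundary}\label{sec-flat}

We first extend $\nu$ to manifolds with boundary. Throughout, $X$ is a compact four-manifold, not necessarily connected or orientable. Each of its boundary components is declared to be either \emph{free} or \emph{fixed}. Free components are diffeomorphic to $T^3$, while near each fixed component a metric is given.

A metric on $X$ is \emph{admissible} if it agrees with the given one near the fixed components, and is a product $dx^2+\gamma$, with $\gamma$ flat, in a collar of each free component. We set
$$
\nu(X):=\inf\big\{\WW(g)\,:\,g\text{ admissible}\big\}.
$$
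This number is additive under disjoint unions. Fixed components are needed only in Section \ref{sec-min}. All our constructions take place away from them, and all diffeomorphisms are the identity near them.

We recall that the product of a hyperbolic three-manifold with a circle is locally conformally flat. So are the two $S^3$-bundles over $S^1$, and the product of two surfaces of constant curvatures $1$ and $-1$.

\begin{lemma}\label{lem-glue}
If $X'$ is obtained from $X$ by identifying two free boundary components through a diffeomorphism, then $\nu(X')\leq\nu(X)$.
\end{lemma}

\begin{proof}
An admissible metric $g$ on $X$ induces, through the identification, two flat metrics $\gamma_0,\gamma_1$ on $T^3$. Every flat metric on $T^3$ is the pull-back by a diffeomorphism of one with constant coefficients, and every diffeomorphism of $T^3$ is isotopic to a linear one \cite{Wal}. Hence there is a smooth path $\gamma_s$, $s\in[0,1]$, of flat metrics from $\gamma_0$ to $\gamma_1$, constant near the endpoints.

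Insert between the two components the cylinder $T^3\times[0,L]$ with the metric $dx^2+\gamma_{x/L}$. At $x=sL$, the $2$-jet of this metric differs by $O(L^{-1})$ from that of the flat metric $dx^2+\gamma_s$. So the cylinder has curvature $O(L^{-1})$ and volume $O(L)$. We obtain admissible metrics on $X'$ with energy $\WW(g)+O(L^{-1})$, and we let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem-collapse}
{\rm(i)} One has $\nu(T^2\times D^2)=0$, the boundary being free.

{\rm(ii)} Consider the product $dr^2+e^{-2r}\gamma+d\theta^2$ of a hyperbolic cusp $T^2\times[0,\infty)$ with a circle. For every $\eps>0$ there are $r_0>0$ and a metric on $T^2\times[0,r_0+2]\times S^1$ with energy less than $\eps$, which coincides with the given one for $r\leq r_0$ and is a flat product for $r\geq r_0+1$.
\end{lemma}

\begin{proof}
(i) Fix a metric $g_D$ on the disc which is a product near the boundary, and a flat metric $\gamma$ on $T^2$. The metrics $\lambda^2\gamma+g_D$ are admissible. Their curvature is independent of $\lambda$ and their volume is $O(\lambda^2)$. Let $\lambda\to0$.

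(ii) Fix a smooth positive function $f$ on $\RR$, equal to $e^{-s}$ for $s\leq0$ and constant for $s\geq1$, and take
$$
dr^2+e^{-2r_0}f(r-r_0)^2\gamma+d\theta^2 .
$$
The Weyl tensor vanishes outside $\{r_0\leq r\leq r_0+1\}$. On this region the curvature is bounded independently of $r_0$, and the volume is $O(e^{-2r_0})$.
\end{proof}

The next lemma is due to Kobayashi \cite{Kob}.

\begin{lemma}\label{lem-sum}
If $M$ is closed, then $\nu(X\#M)\leq\nu(X)+\nu(M)$, for any choice of local orientations in the connected sum.
\end{lemma}

\begin{proof}
In normal coordinates at an interior point, a metric has the form $\delta+O(|x|^2)$. Cutting off the remainder between the radii $\sigma/2$ and $\sigma$ keeps the curvature bounded as $\sigma\to0$. Hence we can make the metric flat near the point while changing the energy by $O(\sigma^4)$. Do this on both manifolds, and glue two flat annuli by an inversion composed with an orthogonal map. The gluing map is conformal, so the two conformal classes define one on $X\#M$, whose energy is the sum of the two energies.
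\end{proof}

\section{Removal of a torus}\label{sec-torus}

The goal of this section is the following statement.

\begin{prop}\label{pro-torus}
Let $\mathcal U\cong T^2\times D^2$ be a closed tubular neighborhood of a torus $T$ in the interior of $X$. Let $X_T=X\setminus\inte\mathcal U$, the new boundary component being free. Then
$$
\nu(X_T)=\nu(X).
$$
\end{prop}

We start by making the metric flat near the torus.

\begin{lemma}\label{lem-flat}
Let $g$ be an admissible metric on $X$ and let $\eps>0$. There is an admissible metric $g'$ with $\WW(g')\leq\WW(g)+\eps$ such that, on a tubular neighborhood $T\times\{\rho\leq3\rho_0\}$ of $T$,
$$
g'=\gamma+d\rho^2+\rho^2d\theta^2
$$
for some flat metric $\gamma$ on $T$.
\end{lemma}

\begin{proof}
By the uniformization theorem, after a conformal change supported near $T$ we may assume that $g$ induces a flat metric $\gamma$ on $T$. An orthonormal trivialization of the normal bundle and the normal exponential map identify a neighborhood of $T$ with the product of $T$ and a disc. Let $g_0=\gamma+d\rho^2+\rho^2d\theta^2$, and let $\partial$ be its flat connection. The tensor $h=g-g_0$ vanishes at the points of $T$, so
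$$
|h|\leq C\rho,\qquad|\partial h|+|\partial^2h|\leq C .
$$

Fix a smooth function $\beta:\RR\to[0,1]$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$. For small $\sigma>0$ set
$$
\phi=\beta\Big(\frac{\log\rho}{\log\sigma}\Big),\qquad g'=g_0+\phi\,h .
$$
Then $g'=g$ for $\rho\geq\sigma$ and $g'=g_0$ for $\rho\leq\sigma^2$. Being a convex combination of $g$ and $g_0$, the metric $g'$ is uniformly equivalent to $g_0$. Since $\rho|\partial\phi|+\rho^2|\partial^2\phi|\leq C/|\log\sigma|$, we have
$$
|\partial g'|\leq C,\qquad|\partial^2g'|\leq C+\frac{C}{\rho\,|\log\sigma|}\qquad\text{for }\sigma^2\leq\rho\leq\sigma,
$$
with $C$ independent of $\sigma$. The curvature of $g'$ obeys the second bound as well. Therefore
$$
\int_{\{\rho\leq\sigma\}}|W_{g'}|^2dV_{g'}\leq C\sigma^2+\frac{C}{|\log\sigma|^2}\int_{\sigma^2}^{\sigma}\frac{d\rho}{\rho}=C\sigma^2+\frac{C}{|\log\sigma|},
$$
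which is less than $\eps$ for small $\sigma$. We take $\rho_0=\sigma^2/3$.
\end{proof}

Next we construct the hyperbolic manifolds that will replace the expanding end in \eqref{eq-conf}. The only input is the existence of one knot $K\subset T^2\times(0,1)$ whose complement carries a complete hyperbolic metric of finite volume. For example, the alternating chain link with three components in $S^3$ is hyperbolic (see \cite[Chapter 6]{Thu} and \cite{MP}). Two of its components form a Hopf link, whose complement is $T^2\times(0,1)$, and we take the third as $K$.

\begin{lemma}\label{lem-link}
Let $(T,\gamma)$ be a flat two-torus. For every large integer $j$ there are a link $L_j\subset T^2\times(0,1)$ and a complete hyperbolic metric of finite volume on $N_j=(T^2\times(0,1))\setminus L_j$ with the following property. The end of $N_j$ corresponding to $T^2\times\{0\}$ has a neighborhood isometric to
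\begin{equation}\label{eq-cusp}
\Big(T\times[1/j,\infty),\ \frac{\gamma_j+d\rho^2}{\rho^2}\Big),
\end{equation}
where the $\gamma_j$ are flat metrics converging smoothly to $\gamma$.
\end{lemma}

\begin{proof}
Let $N$ be the complement of $K$. Its end at $T^2\times\{0\}$ is a cusp $(\RR^2/\Lambda)\times[1,\infty)$ with metric $\rho^{-2}(|dz|^2+d\rho^2)$, for some lattice $\Lambda\subset\RR^2$. The inclusion of this cusp identifies $\Lambda$ with the fundamental group of $T^2\times(0,1)$.

Write $(T,\gamma)=\RR^2/(\ZZ e_1+\ZZ e_2)$. Choose $v_{j,1},v_{j,2}\in\Lambda$ with $|v_{j,i}-je_i|\leq C$, and let $A_j$ be the linear map with $A_je_i=v_{j,i}/j$. Then $A_j$ tends to the identity. For large $j$, the subgroup $\Lambda_j=\ZZ v_{j,1}+\ZZ v_{j,2}$ therefore has finite index in $\Lambda$.

The covering of $T^2\times(0,1)$ associated with $\Lambda_j$ is again diffeomorphic to $T^2\times(0,1)$. Let $L_j$ be the preimage of $K$. Its complement $N_j$ is a finite cover of $N$, hence hyperbolic of finite volume, and its end at $T^2\times\{0\}$ is $(\RR^2/\Lambda_j)\times[1,\infty)$. The map $(z,\rho)\mapsto(jA_jz,j\rho)$ is an isometry from \eqref{eq-cusp} onto this end, with $\gamma_j=|A_j\,dz|^2$.
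\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-torus}]
Since $X$ is obtained by gluing $T^2\times D^2$ to $X_T$, Lemmas \ref{lem-glue} and \ref{lem-collapse}(i) give $\nu(X)\leq\nu(X_T)$.

Conversely, let $g$ be admissible on $X$ and let $\eps>0$. Take $g'$, $\gamma$ and $\rho_0$ from Lemma \ref{lem-flat}; they are fixed from now on. By uniqueness of tubular neighborhoods, we can identify $X_T$ with the complement of $\{\rho<\rho_0\}$.

Choose smooth functions $\psi>0$ and $\zeta\in[0,1]$ of $\rho\in[\rho_0,3\rho_0]$ such that $\psi=\rho$ and $\zeta=1$ near $\rho_0$, while $\psi=1$ and $\zeta=0$ near $3\rho_0$. With $\gamma_j$ as in Lemma \ref{lem-link}, replace $g'$ on the shell $\{\rho_0\leq\rho\leq3\rho_0\}$ by
$$
g_j=\psi^{-2}\big(\gamma+\zeta(\gamma_j-\gamma)+d\rho^2+\rho^2d\theta^2\big).
$$
As $j\to\infty$, these metrics converge smoothly on the shell to a conformally flat one. So we can fix $j>1/\rho_0$ such that the energy of $g_j$ on the shell is less than $\eps$.

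Near $\rho=\rho_0$ we have
$$
g_j=\frac{\gamma_j+d\rho^2}{\rho^2}+d\theta^2 .
$$
Let $N_j'$ be obtained from $N_j$ by deleting the part $\{\rho>\rho_0\}$ of the cusp \eqref{eq-cusp}. Then $g_j$ extends smoothly, by the product metric, to
$$
X_T\cup\big(N_j'\times S^1\big),
$$
the two pieces being glued along $\{\rho=\rho_0\}$. The added piece is locally conformally flat, so it has zero energy.

This manifold has finitely many ends, each the product of a hyperbolic cusp with $S^1$. There is one for each component of $L_j$, and one corresponding to $T^2\times\{1\}$. We truncate all of them by Lemma \ref{lem-collapse}(ii), at a total cost less than $\eps$. The result is an admissible metric, with energy at most $\WW(g)+3\eps$, on
$$
X'=X_T\cup\big(E_j\times S^1\big),\qquad E_j=\big(T^2\times[0,1]\big)\setminus\inte V_j .
$$
Here $V_j$ is a closed tubular neighborhood of $L_j$, and the gluing is along $T^2\times\{0\}\times S^1$.

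Finally, we glue $V_j\times S^1$ back into $X'$. This gives $X_T$ with the collar $T^2\times[0,1]\times S^1$ attached, which is diffeomorphic to $X_T$. Since $V_j\times S^1$ is a finite union of copies of $T^2\times D^2$, Lemmas \ref{lem-glue} and \ref{lem-collapse}(i) yield
$$
\nu(X_T)\leq\nu(X')\leq\WW(g)+3\eps .
$$
As $g$ and $\eps$ are arbitrary, $\nu(X_T)\leq\nu(X)$.
\end{proof}

\section{Proof of Theorem \ref{teo-inf}}\label{sec-inf}

Recall that a surgery on a circle replaces an embedded copy of $S^1\times B^3$ by $D^2\times S^2$. A surgery on a two-sphere is the inverse operation. Both can be expressed in terms of tori.

\begin{prop}\label{pro-surg}
If $X'$ is obtained from $X$ by a surgery on a circle or on a two-sphere in its interior, then $\nu(X')=\nu(X)$.
\end{prop}

\begin{proof}
By symmetry we can assume that
$$
X=Z\cup(S^1\times B^3),\qquad X'=Z\cup(D^2\times S^2),
$$
with both gluings along the same boundary component $S^1\times S^2$ of $Z$. Let $V_0\subset\inte B^3$ be an unknotted solid torus and set $A=B^3\setminus\inte V_0$. The complement of $\inte V_0$ in $S^3$ is a solid torus $V$, so $A=V\setminus\inte B$ for a ball $B\subset\inte V$. The set $S^1\times V_0$ is a tubular neighborhood of a torus in $X$, and Proposition \ref{pro-torus} gives
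\begin{equation}\label{eq-ZA}
\nu\big(Z\cup(S^1\times A)\big)=\nu(X).
\end{equation}

\smallskip

\emph{Step 1: $\nu(X')\leq\nu(X)$.} Applying \eqref{eq-ZA} to $S^4=(D^2\times S^2)\cup(S^1\times B^3)$, we get
$$
\nu\big((D^2\times S^2)\cup(S^1\times A)\big)=\nu(S^4)=0 .
$$
Let $f$ be a diffeomorphism of $\partial V$ such that $V\cup_fV=S^3$. Then $A\cup_fA$ is $S^3$ with two open balls removed, that is, $S^2\times[0,1]$. If we glue $Z\cup(S^1\times A)$ to $(D^2\times S^2)\cup(S^1\times A)$ by $\mathrm{id}_{S^1}\times f$, we therefore obtain
$$
Z\cup\big(S^1\times S^2\times[0,1]\big)\cup(D^2\times S^2).
$$
The resulting identification of the two copies of $S^1\times S^2$ is the product of $\mathrm{id}_{S^1}$ with a diffeomorphism of $S^2$, so it extends over $D^2\times S^2$. Hence this manifold is $X'$, and the claim follows from Lemma \ref{lem-glue}.

\smallskip

\emph{Step 2: $\nu(X)\leq\nu(X')$.} Fill in the new boundary component $S^1\times\partial V$ of $Z\cup(S^1\times A)$ with $D^2\times\partial V$, and call the result $X''$. By Proposition \ref{pro-torus} and \eqref{eq-ZA}, $\nu(X'')=\nu(X)$. Moreover
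$$
X''=Z\cup\Big(\partial(D^2\times V)\setminus(S^1\times\inte B)\Big).
$$
Write $V$ as the boundary connected sum of a ball $B'$, containing $B$ in its interior, and a solid torus $V'$. Then $D^2\times V$ is the boundary connected sum of $D^2\times B'$ and $D^2\times V'\cong S^1\times B^4$. Thus
$$
\partial(D^2\times V)=\partial(D^2\times B')\,\#\,(S^1\times S^3),
$$
the sum being performed away from $S^1\times B$. The manifold
$$
\partial(D^2\times B')\setminus(S^1\times\inte B)=\big(S^1\times(B'\setminus\inte B)\big)\cup(D^2\times\partial B')
$$
is $D^2\times S^2$ with a collar attached. It follows that $X''=X'\#(S^1\times S^3)$. By Lemma \ref{lem-sum}, $\nu(X)=\nu(X'')\leq\nu(X')$.
\end{proof}

\begin{rem}
Step 1 alone disproves Conjecture \ref{conj}, because $S^2\times S^2$ is obtained from $S^4$ by one surgery on a circle. The almost minimizing metrics consist of two round spheres and two products $N_j\times S^1$, joined and closed up by regions of small energy.
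\end{rem}

\begin{proof}[Proof of Theorem \ref{teo-inf}]
The lower bound follows from \eqref{eq-sign}. For the upper bound we first choose a closed connected manifold $M_0$, bordant to $M$, for which the estimate is clear. We use the computation of the four-dimensional bordism groups by Rokhlin and Thom \cite{Thom}.

Suppose that $M$ is orientable, and orient it so that $\tau=\tau(M)\geq0$. The oriented bordism class is determined by the signature. Hence $M$ is oriented bordant to the connected sum $M_0$ of $\tau$ copies of $\CP^2$, with $M_0=S^4$ if $\tau=0$. The Fubini--Study metric has $W^-=0$, so its energy is $48\pi^2$. By Lemma \ref{lem-sum}, $\nu(M_0)\leq48\pi^2\tau$.

Suppose instead that $M$ is not orientable. The unoriented bordism group is $\ZZ_2\oplus\ZZ_2$, generated by $\RP^4$ and $\RP^2\times\RP^2$. The surface $\Sigma=\RP^2\#\RP^2\#\RP^2$ is bordant to $\RP^2$ and has a hyperbolic metric. So the group is also generated by $\RP^4$ and $\RP^2\times\Sigma$, both of which are locally conformally flat. Thus $M$ is bordant to one of these two manifolds, to their connected sum, or to $S^4$. Call this manifold $M_0$; then $\nu(M_0)=0$.

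In both cases it remains to show that $\nu(M)\leq\nu(M_0)$. Let $Y$ be a connected bordism from $M_0$ to $M$, oriented in the first case. It has a handle decomposition relative to $M_0$ with no handles of index $0$ or $5$, in which handles are attached in order of increasing index \cite{Mil}. Let $M_1$ be the level reached after the $1$-handles, and $M_3$ the level reached after the $3$-handles.

The manifold $M_1$ is the connected sum of $M_0$ with finitely many $S^3$-bundles over $S^1$, so $\nu(M_1)\leq\nu(M_0)$ by Lemma \ref{lem-sum}. The manifold $M_3$ is obtained from $M_1$ by surgeries on circles and two-spheres, so $\nu(M_3)=\nu(M_1)$ by Proposition \ref{pro-surg}.

Seen from $M$, the $4$-handles are $1$-handles. Hence $M_3$ is the connected sum of $M$ with finitely many $S^3$-bundles over $S^1$. If $Y$ is oriented, these bundles are trivial. If $M$ is not orientable, we may also take them to be trivial, by sliding one foot of a handle around an orientation-reversing loop. In either case $M_3=M\#k(S^1\times S^3)$ for some $k\geq0$. A surgery on $S^1\times\{\mathrm{pt}\}$ turns $S^1\times S^3$ into $S^4$, so $k$ surgeries on circles turn $M_3$ into $M$. Using Proposition \ref{pro-surg} once more, we conclude that
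$$
\nu(M)=\nu(M_3)=\nu(M_1)\leq\nu(M_0).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
(i) A minimizer would have $W\equiv0$. By \cite{Kui}, a closed, simply connected, locally conformally flat manifold is diffeomorphic to the sphere.

(ii) If $\tau(M)\leq0$, then \eqref{eq-sign} gives $\WW=48\pi^2|\tau(M)|+2\int|W^+|^2dV$. By Theorem \ref{teo-inf} there is a metric $g$ with $\int|W_g^+|^2dV_g<\eps^2$. For small $\eta>0$, the conformal metric $(|W^+_g|^2+\eta)^{1/2}g$ has volume $v<\eps^2$ and satisfies $|W^+|\leq1$. After rescaling to unit volume, $|W^+|\leq v^{1/2}<\eps$. If $\tau(M)=0$, the same argument applies to $W$.

(iii) By \eqref{eq-gb}, $\mathfrak F^2_{-1/3}=\frac12\WW-16\pi^2\chi(M)$. Moreover $\int Q\,dV=-\frac12\mathfrak F^2_{-1/3}$. The claims follow from Theorem \ref{teo-inf}.
\end{proof}

\section{Proof of Theorem \ref{teo-min}}\label{sec-min}

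We lower the energy by attaching a small handle, and then remove the handle by Proposition \ref{pro-surg}. The first step adapts the computations of \cite{GV,MM1}.

\begin{lemma}\label{lem-handle}
Let $(D,g)$ be an oriented closed four-ball, whose boundary is fixed and carries the metric $g$. Suppose that $W^+(p)\neq0$ and $W^-(q)\neq0$ at two distinct interior points $p,q$. Then
$$
\nu\big(D\#(S^1\times S^3)\big)<\WW(g).
$$
\end{lemma}

\begin{proof}
After a conformal change supported near $p$ and $q$, we may assume that the Ricci tensor vanishes at both points. Take positively oriented normal coordinates $x$ at $p$ and negatively oriented normal coordinates $y$ at $q$. Let $W_1$ and $W_2$ be the algebraic Weyl tensors on $\RR^4$ that represent $W(p)$ and $W(q)$ in these coordinates, and set
$$
(H_\alpha)_{ij}(x)=-\tfrac13(W_\alpha)_{ikjl}\,x^kx^l,\qquad\alpha=1,2 .
$$
Near $p$ we have $g=\delta+h_1$ with $h_1=H_1(x)+O(|x|^3)$. Near $q$ we have $g=\delta+H_2(y)+O(|y|^3)$. Each $H_\alpha$ is trace-free and divergence-free, has harmonic coefficients, and satisfies $(H_\alpha)_{ij}x^j=0$.

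The expression
$$
I:=\int_{S^3}\langle H_1,H_2\rangle
$$
is an $SO(4)$-invariant inner product of $W_1$ and $W_2$. The self-dual and anti-self-dual Weyl tensors form inequivalent non-trivial irreducible representations of $SO(4)$. By our choice of orientations, both $W_1$ and $W_2$ have a non-zero self-dual part. By Schur orthogonality, $I$ has mean zero but does not vanish identically as we rotate the coordinates $y$. We fix a rotation for which $I>0$.

\smallskip

\emph{The glued metric.} Let $a>0$ be small, let $0<t<a^2/4$, and write $r=|x|$. Below, $C$ is independent of $a$ and $t$. Remove the balls $\{|x|<t/a\}$ and $\{|y|<t/a\}$, and identify the annulus $\mathcal A=\{t/a\leq r\leq a\}$ with $\{t/a\leq|y|\leq a\}$ by
$$
y=t\,x/r^2 .
$$
This map preserves the orientation of $D$, so the resulting manifold is $D\#(S^1\times S^3)$. Since $(H_2)_{ij}y^j=0$, the pull-back to $\mathcal A$ of the metric near $q$ is conformal to $\delta+h_2$, where
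$$
h_2=t^2r^{-4}H_2(x)+O(t^3r^{-3}).
$$
In these expansions each derivative costs a factor $r^{-1}$.

Choose radial cutoff functions $\eta_1,\eta_2$ with $r|\partial\eta_\alpha|+r^2|\partial^2\eta_\alpha|\leq C$, as follows. The function $\eta_1$ vanishes for $r\leq 3t/(2a)$ and equals $1$ for $r\geq2t/a$. The function $\eta_2$ equals $1$ for $r\leq a/2$ and vanishes for $r\geq 3a/4$. Set $u=\eta_1h_1$ and $v=\eta_2h_2$.

The metric $\delta+u+v$ on $\mathcal A$ equals $g$ near $|x|=a$ and is conformal to $g$ near $|y|=a$. Together with $g$ it defines a conformal class on $D\#(S^1\times S^3)$. Let $g'$ be an admissible metric in this class.

\smallskip

\emph{Expansion of the energy.} For a symmetric tensor $w$ on $\mathcal A$, let $E(w)$ be the energy of $\delta+w$ and let $Jw=(w,r\,\partial w,r^2\partial^2w)$. By scaling,
$$
E(w)=\int_{\mathcal A}r^{-4}\,\Phi(Jw)\,dx,
$$
where $\Phi$ is a fixed smooth function near the origin, with $\Phi(0)=0$ and $d\Phi(0)=0$. Its quadratic part is $r^4|\DD w|^2$, where $\DD$ is the linearization of the Weyl tensor at $\delta$. On $\mathcal A$ we have
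$$
|Ju|\leq Cr^2\leq Ca^2,\qquad|Jv|\leq Ct^2r^{-2}\leq Ca^2 .
$$
The regions where $\eta_1\neq1$ and $\eta_2\neq1$ contribute at most $C(t/a)^4$ to $E(u)$ and $E(v)$, respectively. By conformal invariance, $E(u)+E(v)$ is therefore at most the energy of $g$ on $\{|x|\leq a\}\cup\{|y|\leq a\}$ plus $C(t/a)^4$. Hence
$$
\WW(g')-\WW(g)\leq E(u+v)-E(u)-E(v)+C(t/a)^4 .
$$
Taylor's formula gives
$$
\Phi(Ju+Jv)-\Phi(Ju)-\Phi(Jv)=2r^4\langle\DD u,\DD v\rangle+O\big(|Ju|\,|Jv|\,(|Ju|+|Jv|)\big),
$$
and the remainder contributes $O(t^2a^2)$ to the energy. Now replace $u$ and $v$ by their leading terms $u_0$ and $t^2v_0$, where
$$
u_0=\eta_1H_1,\qquad v_0=\eta_2\,r^{-4}H_2 .
$$
The error is at most $C\int_{t/a}^a(t^2r+t^3r^{-1})\,r^{-1}dr\leq Ct^2a$. We arrive at
\begin{equation}\label{eq-exp}
\WW(g')-\WW(g)\leq2t^2\int_{\mathcal A}\langle\DD u_0,\DD v_0\rangle\,dx+Ct^2a+C(t/a)^4 .
\end{equation}

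\smallskip

\emph{The interaction term.} The tensors $u_0$ and $v_0$ are trace-free and divergence-free, and their supports meet in a compact subset of the interior of $\mathcal A$. For such tensors the linearized Ricci tensor is $-\frac12\Delta$ applied to the tensor, and the linearized scalar curvature vanishes. The second variation of \eqref{eq-gb} at the flat metric then gives
$$
2\int_{\mathcal A}\langle\DD u_0,\DD v_0\rangle\,dx=\int_{\mathcal A}\langle\Delta u_0,\Delta v_0\rangle\,dx .
$$
We have $\Delta(r^\lambda H_\alpha)=\lambda(\lambda+6)\,r^{\lambda-2}H_\alpha$. So $\Delta u_0$ is supported in $\{r\leq2t/a\}$, where $\Delta v_0=-8r^{-6}H_2$, and $r^{-6}H_2$ is harmonic. The tensors $H_1$ and $r^{-6}H_2$ are homogeneous of degrees $2$ and $-4$. Green's formula thus yields
$$
\int_{\mathcal A}\langle\Delta u_0,\Delta v_0\rangle\,dx=-8\,(2+4)\,I=-48\,I .
$$
Substituting in \eqref{eq-exp}, we find
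$$
\WW(g')-\WW(g)\leq t^2\big(-48\,I+Ca+Ct^2a^{-4}\big).
$$
This is negative if we choose first $a$ and then $t$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo-min}]
Suppose that $g$ is half conformally flat. If $W\equiv0$ there is nothing to prove, so let $M$ be oriented with $W^-_g\equiv0$. By Chern--Weil theory, the integral of $|W^+|^2-|W^-|^2$ over a compact set $K$ does not change when the metric is modified only in $K$. Hence, if $g'=g$ outside $K$,
$$
\int_K|W_{g'}|^2dV_{g'}\geq\int_K\big(|W^+_{g'}|^2-|W^-_{g'}|^2\big)dV_{g'}=\int_K|W_g|^2dV_g ,
$$
and $g$ is minimizing.

Conversely, suppose that $g$ is not half conformally flat. We claim that some embedded closed ball $D\subset M$, suitably oriented, satisfies the hypotheses of Lemma \ref{lem-handle}.

If $M$ is oriented, the open sets $\{W^+\neq0\}$ and $\{W^-\neq0\}$ are non-empty. We choose distinct points $p$ and $q$ in them, and thicken an embedded arc from $p$ to $q$. If the two sets have a common point, then $D$ can be taken in any prescribed neighborhood of it.

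If $M$ is not orientable, there is a small oriented ball on which $W^+\neq0$. We choose distinct points $p,q$ in it, and join them by an embedded arc along which the local orientation is reversed. A thickening $D$ of this arc, oriented as the small ball at $p$, has $W^+(p)\neq0$ and $W^-(q)\neq0$. This proves the claim.

Regard $\partial D$ as fixed, with the metric $g$. One surgery on a circle turns $D\#(S^1\times S^3)$ into $D$. By Proposition \ref{pro-surg} and Lemma \ref{lem-handle},
$$
\nu(D)=\nu\big(D\#(S^1\times S^3)\big)<\int_D|W_g|^2dV_g .
$$
So there is a metric on $D$ that equals $g$ near $\partial D$ and has strictly smaller energy. Extending it by $g$, we see that $g$ is not minimizing. The last assertion of the theorem follows from the choice of $D$.
\end{proof}

\begin{rem}
On $S^2\times S^2$ the product metric has $|W^+|=|W^-|>0$ everywhere, so its energy can be lowered inside any ball. This is compatible with Kobayashi's stability result, because our competitors are not small perturbations in $C^2$.
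\end{rem}

\end{document}
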